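\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,booktabs,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mes}{mes}
\def\le{\leqslant}\def\ge{\geqslant}
\def\d{\,{\rm d}}\def\eps{\varepsilon}
\def\grM{\mathfrak M}\def\grN{\mathfrak N}
\def\grK{\mathfrak K}\def\grk{\mathfrak k}

\begin{document}
\title[Waring's problem]{On Waring's problem:\\ sums of twelve ascending powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P05, 11P55, 11L15}
\keywords{Waring's problem, ascending powers, smooth Weyl sums, Hardy-Littlewood method.}

\begin{abstract}
We prove that every large natural number has the form
\[
x_1^2+x_2^3+\ldots+x_{12}^{13},
\]
with $x_i\in\mathbb N$. This problem goes back to Roth, and the best earlier result, due to Liu and Zhao, required thirteen summands. The principal tool is a version of efficient differencing for matrix-valued exponential sums. It yields square-root cancellation in the $(k+1)$-th moment of a smooth Weyl sum of degree $k$.
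\end{abstract}
\maketitle

\section{Introduction}
Given integers $2\le k_1\le\ldots\le k_s$, we consider the equation
\begin{equation}\label{1.1}
x_1^{k_1}+x_2^{k_2}+\ldots+x_s^{k_s}=n
\end{equation}
in natural numbers $x_i$, and write $\theta=1/k_1+\ldots+1/k_s$. In their effective form of the theorem of Fre\u\i man and Scourfield \cite{Sco}, Br\"udern and Wooley \cite{BWF} showed that \eqref{1.1} is soluble for all large $n$ when $\theta\ge 2\log k_1+4.71$. Chow and Dietmann \cite{CD} have since proved that $G(k)\ll k$ in Waring's problem, and Davidson \cite{Dav} has obtained a linear bound for the number of consecutive exponents required when $k_1$ is large. Our concern is the classical instance of \eqref{1.1}, in which the exponents are $2,3,4,\ldots$. As in \cite{BWF}, let $R(2,1)$ be the least number of summands that suffices in this case for all large $n$.

\begin{theorem}\label{t1.1}
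One has $R(2,1)\le 12$. Thus, every sufficiently large natural number is of the form $x_1^2+x_2^3+\ldots+x_{12}^{13}$, with $x_i\in\mathbb N$.
\end{theorem}

Roth \cite{Roth} proved in 1951 that $R(2,1)\le 50$. After a series of reductions by Thanigasalam, Vaughan and Br\"udern, for which we refer to the bibliography of \cite{BWF}, Ford \cite{Ford} reached $14$ in 1996. The bound $13$ was obtained twenty-five years later by Liu and Zhao \cite{LZ}. Recently Mermet \cite{Mer} showed that the last of their exponents can be enlarged, so that all large integers are of the form
\[
x_1^2+x_2^3+\ldots+x_{11}^{12}+x_{12}^{13}+x_{13}^{17}.
\]
The next theorem contains Theorem \ref{t1.1}, and shows also that the thirteenth power may be deleted from this expression.

\begin{theorem}\label{t1.2}
Let $l$ be an integer with $13\le l\le 17$. There is a constant $A$ such that, for large $n$, the equation
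\[
x_1^2+x_2^3+\ldots+x_{11}^{12}+x_{12}^{l}=n
\]
has $\gg n^{\theta-1}(\log n)^{-A}$ solutions in natural numbers.
\end{theorem}

Even with square-root cancellation throughout the minor arcs, the usual form of the circle method requires $\theta>2$, as is noted in \cite{BWF}. In Roth's problem this means ten summands. Our estimates do not reach eleven. When two squares are present, however, they do attain the limit $\theta>2$.

\begin{theorem}\label{t1.3}
Suppose that $s\ge 8$, $k_1=k_2=2<k_3$ and $\theta>2$. Then \eqref{1.1} is soluble for all large $n$.
\end{theorem}

Behind these conclusions lies the following mean value estimate.

\begin{theorem}\label{t1.4}
Let $k\ge3$ and $R\ge2$, and let $\mathcal P_1,\ldots,\mathcal P_j$ be pairwise disjoint sets of primes in $(R,2R]$. Then, with $P=R^j$, one has
\[
\int_0^1\Bigl|\sum_{p_1\in\mathcal P_1}\cdots\sum_{p_j\in\mathcal P_j}
e\bigl(\alpha(p_1\cdots p_j)^k\bigr)\Bigr|^{k+1}\d\alpha
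\ll_{j,k}P^{(k+1)/2}R^{3(k+1)^2/4}.
\]
\end{theorem}

The power of $R$ is at most $P^\eps$ when $j$ is large, so this is square-root cancellation. For sums over all integers, comparable bounds follow from the determinant method, but there $k$ has to be at least exponentially large in terms of the moment (see \cite{SW}).

In Vaughan's iterative method \cite{Vau89}, a common factor is extracted from all but two variables, and those two are then congruent to a large modulus. We replace the moment by the trace of a power of a matrix, and perform this step alternately on the rows and on the columns. In effect, the variables stand in a cycle, and each is tied to its two neighbours by congruences to different moduli. Eventually all the variables are essentially determined by one of them, and the resulting saving pays for the whole iteration.

Notation and a general criterion for solubility are set out in \S2, and Theorem \ref{t1.4} is proved in \S3. In \S4 we obtain sharper estimates for cubes, biquadrates and fifth powers. These rest on mean values of differenced sums of the type studied by Vaughan and Wooley \cite{Vau89,VW}. We let the size of the extracted factor depend on the size of the exponential sum, a device that is also central to \cite{CD}. In \S5 we pass to higher moments by Wooley's repeated efficient differencing \cite{Woo92,Woo93}. The minor arcs are treated in \S6, using the rescaling idea of \cite{LZ,BWL}, and the major arcs in \S7.

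The letter $p$ always denotes a prime, and $e(z)=e^{2\pi{\rm i}z}$. Statements involving $\eps$ are asserted for every $\eps>0$.

\section{Preliminary infrastructure}
Fix $k\ge3$, and let $R>k$ be large. Given pairwise disjoint sets $\mathcal P_1,\ldots,\mathcal P_j$ of primes in $(R,2R]$, put
\[
\mathcal D_j=\{p_1\cdots p_j:p_i\in\mathcal P_i\}
\quad\text{and}\quad
f(\alpha)=\sum_{x\in\mathcal D_j}e(\alpha x^k),
\]
where $\mathcal D_0=\{1\}$. Let $\mathcal F_j$ be the class of all such sums, and define
\[
U_u(j)=\max_{f\in\mathcal F_j}\int_0^1|f(\alpha)|^u\d\alpha.
\]
In \S\S2--5 we write $P=R^j$. The set $\mathcal D_j$ has at most $P$ elements, all in $[P,2^jP]$. When $0\le i\le j$, we may separate $i$ of the primes and write
\begin{equation}\label{2.1}
f(\alpha)=\sum_{m\in\mathcal D_i}g(\alpha m^k),\qquad g\in\mathcal F_{j-i}.
\end{equation}

Implicit constants may depend on $j$ and on the exponents in play, but not on $R$ or the sets $\mathcal P_i$. We write $X\lesssim Y$ when $X\ll R^CY$ for a constant $C$ that is \emph{independent of $j$}. A pair of real numbers $(u,c)$, with $u\ge2$ and $0\le c\le\min\{k,u/2\}$, is \emph{permissible} for $k$ if
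\[
U_u(j)\lesssim P^{u-c}\quad(j\ge0).
\]
Thus $(2,1)$ is permissible, and Theorem \ref{t1.4} shows that $(k+1,(k+1)/2)$ is permissible. A permissible pair remains so when $u$ is increased or $c$ is decreased.

The basic differencing step is recorded in the following lemma.

\begin{lemma}\label{l2.1}
Let $\Psi\in\mathbb Z[z]$ have degree $l\ge1$, let $m$ be a product of $i$ distinct primes, and put $q=m^k$. Let $\mathcal Z$ be a finite set of integers $z$ with $(\Psi'(z),m)=1$, and let $w\ge0$ be integrable of period $1$. Then
\[
\int_0^1\Bigl|\sum_{z\in\mathcal Z}e(\alpha\Psi(z))\Bigr|^2w(q\alpha)\d\alpha
\le l^i\int_0^1\sum_{\substack{z,z'\in\mathcal Z\\ q\mid z-z'}}
e\Bigl(\beta\frac{\Psi(z)-\Psi(z')}{q}\Bigr)w(\beta)\d\beta.
\]
\end{lemma}

\begin{proof}
Average the integrand on the left over the translations $\alpha\mapsto\alpha+a/q$. The squared modulus becomes a sum of squared moduli, one for each class of $\Psi(z)$ modulo $q$. By Hensel's lemma, each such class arises from at most $l^i$ classes of $z$ modulo $q$. Separate these by Cauchy's inequality, and substitute $\beta=q\alpha$.
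\end{proof}

The circle method enters through the next theorem, proved in \S\S6 and 7.

\begin{theorem}\label{t2.2}
Let $r\in\{1,2\}$ and $s\ge8$, and suppose that $k_r=2<k_{r+1}$. For $r<i\le s$, let $(u_i,c_i)$ be permissible for $k_i$, with $u_i\ge k_i+1$. Suppose that
\begin{equation}\label{2.2}
\sum_{i>r}\frac1{u_i}\le1
\quad\text{and}\quad
\Lambda:=\sum_{i>r}\frac{c_i}{k_iu_i}>1-\frac r4.
\end{equation}
Then, for some constant $A$ and all large $n$, the equation \eqref{1.1} has $\gg n^{\theta-1}(\log n)^{-A}$ solutions.
\end{theorem}

\section{An estimate of diagonal type}
In this section we prove Theorem \ref{t1.4}. Put
\[
\lambda=(k+1)/2\quad\text{and}\quad\phi=1/(\lambda-1),
\]
so that $0<\phi\le1$. All functions in this section are continuous on $\mathbb R$ and have an integer period, and $\langle\,\cdot\,\rangle$ denotes the mean over a period. For a function $A$ with values in the complex matrices of a given finite size, write
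\[
\|A\|_u=\bigl\langle\tr (A^*A)^{u/2}\bigr\rangle^{1/u}\quad(u\ge1).
\]
These are norms, and they satisfy H\"older's inequality (see \cite[Chapter IV]{Bha}). They are unchanged by transposition, by taking adjoints and by dilating the argument. They do not increase when $A$ is multiplied by a matrix of operator norm at most $1$. We also need the inequality of Lieb and Thirring \cite{LT}: when $X$ and $Y$ are positive semidefinite and $\tau\ge1$, one has
\begin{equation}\label{3.1}
\tr(YXY)^\tau\le\tr(Y^\tau X^\tau Y^\tau).
\end{equation}

\begin{lemma}\label{l3.1}
When $G$ and $H$ have the same number of rows, one has
\[
\|G^*H\|_\lambda\le\|H\|_{2\lambda}^{1-\phi}
\bigl\langle\tr\bigl(HH^*(GG^*)^{\lambda-1}\bigr)\bigr\rangle^{\phi/2}.
\]
\end{lemma}

\begin{proof}
This is an identity when $\lambda=2$. Otherwise, put $Y=(HH^*)^{1/2}$. Since $\phi/2+(1-\phi)/(2\lambda)=1/\lambda$, H\"older's inequality gives
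\[
\|G^*H\|_\lambda=\|G^*Y\|_\lambda
\le\|G^*Y^\phi\|_{2/\phi}\|Y\|_{2\lambda}^{1-\phi}.
\]
It remains to note that, by \eqref{3.1},
\[
\tr(Y^\phi GG^*Y^\phi)^{1/\phi}\le\tr\bigl(Y(GG^*)^{\lambda-1}Y\bigr).\qedhere
\]
\end{proof}

We now define the matrices. Fix the sets $\mathcal P_i$. Let $\mathcal I_a$ be the set of pairs $(\mathbf m,\rho)$, where $\mathbf m$ is an ordered $a$-tuple of primes in $(R,2R]$, not necessarily distinct, and $\rho\in m^{-k}\mathbb Z/\mathbb Z$. Here and below, $m$ is the product of the entries of $\mathbf m$. We write $E[\iota,\iota']$ for the matrix with entry $1$ in position $(\iota,\iota')$ and $0$ elsewhere. Define the $\mathcal I_a\times\mathcal I_b$ matrix
\begin{equation}\label{3.2}
F_{j,a,b}(\alpha)=\sum_{x,\mathbf m,\mathbf m'}
e\Bigl(\alpha\Bigl(\frac{x}{mm'}\Bigr)^k\Bigr)
E[(\mathbf m,\rho),(\mathbf m',\sigma)].
\end{equation}
The sum is over $x\in\mathcal D_j$, $a$-tuples $\mathbf m$ and $b$-tuples $\mathbf m'$ for which $x$, $m$ and $m'$ are pairwise coprime. The labels $\rho$ and $\sigma$ are determined uniquely by the partial fraction decomposition
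\begin{equation}\label{3.3}
\Bigl(\frac{x}{mm'}\Bigr)^k\equiv\rho+\sigma\pmod1.
\end{equation}
Put $N(j,a,b)=\|F_{j,a,b}\|_{2\lambda}$. This is symmetric in $a$ and $b$, and $N(j,0,0)^{2\lambda}$ is the integral in Theorem \ref{t1.4}.

\begin{lemma}\label{l3.2}
Let $j\ge1$, and write
\[
N=N(j,a,b),\quad N_-=N(j-1,a,b),\quad N_+=N(j,a,b+1).
\]
Then
\[
N^2\le RN_-^2+R^{1-\phi/2}(N+N_-)^{1-\phi}N_+^\phi N_-.
\]
\end{lemma}

\begin{proof}
Write $F=F_{j,a,b}$, $G=F_{j-1,a,b}$ and $K=F_{j,a,b+1}$. For $p\in\mathcal P_j$, let $F_p$ be the part of \eqref{3.2} with $p\mid x$, so that $F=\sum_pF_p$. Define the partial permutation matrix
\[
S_p=\sum_{\substack{(\mathbf m,\rho)\in\mathcal I_a\\ p\nmid m}}
E[(\mathbf m,\rho),(\mathbf m,p^k\rho)],
\]
and let $S_p'$ be its analogue on $\mathcal I_b$. Replacing $x$ by $px$ multiplies both labels in \eqref{3.3} by $p^k$, and hence
\[
F_p(\alpha)=S_p^*G(\alpha p^k)S_p'.
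\]
In particular $\|F_p\|_{2\lambda}\le N_-$. Put $H_p(\beta)=S_p(F-F_p)(\beta p^{-k})$. Then $\|H_p\|_{2\lambda}\le N+N_-$, and
\[
\|F_p^*(F-F_p)\|_\lambda\le\|G^*H_p\|_\lambda.
\]
We have $N^2=\|F^*F\|_\lambda$ and $F^*F=\sum_pF_p^*F_p+\sum_pF_p^*(F-F_p)$. Lemma \ref{l3.1}, followed by H\"older's inequality in $p$, therefore shows that
\begin{equation}\label{3.4}
N^2\le RN_-^2+R^{1-\phi/2}(N+N_-)^{1-\phi}\Bigl(\sum_pI_p\Bigr)^{\phi/2},
\end{equation}
where $I_p=\langle\tr(H_pH_p^*W)\rangle$ and $W=(GG^*)^{\lambda-1}$.

For $h\in\mathbb Z$, let $D_h$ be the diagonal matrix with entry $e(h\rho)$ at $(\mathbf m,\rho)\in\mathcal I_a$, and let $D_h'$ be its analogue on $\mathcal I_b$. By \eqref{3.3} one has $G(\beta+h)=D_hG(\beta)D_h'$, whence $W(\beta+h)=D_hW(\beta)D_h^*$. Consequently,
\begin{equation}\label{3.5}
I_p=\bigl\langle\tr\bigl(D_h^*H_p(\beta+h)H_p(\beta+h)^*D_hW(\beta)\bigr)\bigr\rangle.
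\end{equation}
Now $H_p$ is a sum over those $x,\mathbf m,\mathbf m'$ for which $x$, $m$ and $m'p$ are pairwise coprime. For each of these, write $\xi=x/(mm'p)$ and
\[
\xi^k\equiv\rho+\sigma\pmod 1,\qquad
\rho\in m^{-k}\mathbb Z/\mathbb Z,\quad\sigma\in(m'p)^{-k}\mathbb Z/\mathbb Z.
\]
Then
\[
D_h^*H_p(\beta+h)=\sum_{x,\mathbf m,\mathbf m'}e(\beta\xi^k)e(h\sigma)
E[(\mathbf m,\rho),(\mathbf m',p^k\sigma)].
\]
Multiply this matrix by its adjoint, and average over $h$ modulo a common multiple of all the denominators. A pair of terms survives precisely when they have the same $\mathbf m'$ and the same $\sigma$. The average is thus $K_p(\beta)K_p(\beta)^*$, where $K_p$ consists of the columns of $K$ whose tuple ends in $p$. Both $W$ and $KK^*-\sum_pK_pK_p^*$ are positive semidefinite, so \eqref{3.5} yields
\[
\sum_pI_p\le\langle\tr(KK^*W)\rangle\le N_+^2N_-^{2\lambda-2}.
\]
The lemma follows on inserting this bound into \eqref{3.4}.
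\end{proof}

The iteration stops when the matrices have become sparse. From now on, write $N(j,t)=N(j,\lceil t/2\rceil,\lfloor t/2\rfloor)$.

\begin{lemma}\label{l3.3}
When $j\le(\lambda-1)t$, one has $N(j,t)^2\ll_{j,t}R^{2\lambda+(j+t)/\lambda}$.
\end{lemma}

\begin{proof}
Let $a+b=t$ and $|a-b|\le1$, and consider the terms of \eqref{3.2} in a given row $(\mathbf m,\rho)$. By \eqref{3.3}, the unit $(x/m')^k$ is fixed modulo $m^k$, so $x/m'$ lies in one of at most $k^a$ classes modulo $m^k$. Two distinct fractions in the same class differ by $\gg R^{ka-2b}$, and every such fraction is $O(R^{j-b})$. The fractions are reduced, so each accounts for $O(1)$ terms. The row therefore contains $O(1+R^{j+b-ka})$ terms. This is $O(R^\lambda)$, because
\[
ka-b\ge\tfrac12k(t-1)-\tfrac12(t+1)=(\lambda-1)t-\lambda.
\]
The same holds for the columns, and hence the operator norm of $F_{j,a,b}(\alpha)$ is $O(R^\lambda)$. Its rank is at most the number of terms, which does not exceed $R^{j+t}$. The asserted bound follows.
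\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.4}]
We may suppose that $R$ is large. We claim that
\begin{equation}\label{3.6}
N(j,t)^2\ll B(j,t):=R^{j+3\lambda-(\lambda-2)t}
\end{equation}
for all non-negative integers $j$ and $t$ with $(\lambda-1)t\le j+\lambda$. We use induction on $j$ and, for each $j$, descending induction on $t$.

If $j\le(\lambda-1)t$, then \eqref{3.6} follows from Lemma \ref{l3.3}. Indeed, the required inequality between the exponents is $(\lambda-1)^2t\le(\lambda-1)j+\lambda^2$, which holds in our range.

If instead $j>(\lambda-1)t$, then both $(j-1,t)$ and $(j,t+1)$ lie in the range of the claim. With $B=B(j,t)$, we have $N_-^2\ll B/R$ and $N_+^2\ll BR^{2-\lambda}$. Since $\phi(\lambda-1)=1$, the powers of $R$ in Lemma \ref{l3.2} cancel, and
\[
N^2\ll B+(N+B^{1/2})^{1-\phi}B^{(1+\phi)/2}.
\]
Hence $N^2\ll B$, completing the induction. The case $t=0$ gives $N(j,0)^{2\lambda}\ll R^{j\lambda+3\lambda^2}$, as required.
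\end{proof}

\section{Enhanced estimates for small exponents}
For $k\le5$ there is more to be gained from a single difference. Let $0\le i\le j$ and $M=R^i$, and put
\[
G(\beta)=\sum_{m\in\mathcal D_i}\ \sum_{x,y}e\Bigl(\beta\frac{x^k-y^k}{m^k}\Bigr).
\]
The inner sum is over distinct $x,y\in\mathcal D_j$ with $(xy,m)=1$ and $m^k\mid x-y$.

\begin{lemma}\label{l4.1}
Suppose either that $k\ge3$ and $(t,a,b)=(2,0,k+1)$, or that $k\in\{4,5\}$ and $(t,a,b)=(4,1,3k+1)$. Then
\[
\int_0^1|G(\beta)|^t\d\beta\lesssim(MP)^tP^aM^{-b}.
\]
\end{lemma}

\begin{proof}
Write $x=y+hm^k$ and $H=PM^{-k}$. There are $O(MH)$ pairs $(m,h)$, and $G$ has $O(MHP)$ terms.

Suppose that a term has frequency $\nu$, necessarily non-zero. Then $(x^k-y^k)/(x-y)$ divides $\nu$. With $\zeta=e(1/k)$, it follows that $x-\zeta y$ divides $\nu$ in $\mathbb Z[\zeta]$. There are $O(R^\eps)$ ideals dividing $\nu$. By Dirichlet's unit theorem, each has $O(R^\eps)$ generators whose conjugates are all $O(P)$. The number $x-\zeta y$ determines $x$ and $y$, and then $\nu$ determines $m$. Each frequency thus occurs $O(R^\eps)$ times, and
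\begin{equation}\label{4.1}
\int_0^1|G(\beta)|^2\d\beta\ll R^\eps MHP.
\end{equation}
This is the first assertion.

For the second, write $\Psi_{m,h}(y)=((y+hm^k)^k-y^k)/m^k$. Apply Cauchy's inequality in $(m,h)$ to one factor $|G|^2$. We find that $\int_0^1|G|^4\d\beta\ll MH\,T$, where $T$ counts the solutions of
\[
\Psi_{m,h}(y)-\Psi_{m,h}(y')=\nu,
\]
with $\nu$ running through the differences of the frequencies of two terms of $G$. When $\nu=0$, monotonicity forces $y=y'$, and by \eqref{4.1} there are $O(R^\eps(MHP)^2)$ solutions. When $\nu\ne0$, put $X=y+y'+hm^k$, $Y=y-y'$ and $Z=hm^k$. The equation becomes
\[
\nu=hY(3X^2+Y^2+Z^2)\quad\text{or}\quad2\nu=5hXY(X^2+Y^2+Z^2),
\]
according as $k=4$ or $k=5$. Divisor estimates, including that for representations by $3X^2+Z^2$, show that $\nu$ determines $(h,X,Y,Z)$, and hence $(m,h,y,y')$, up to $O(R^\eps)$ possibilities. Thus $T\ll R^\eps(MHP)^2$, and the fourth moment is $O(R^\eps(MH)^3P^2)$, as asserted.
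\end{proof}

\begin{lemma}\label{l4.2}
Let $(t,a,b)$ be as in Lemma \ref{l4.1}, let $(u,c)$ be permissible, and put $\kappa=b/(b+c)$. Then the pair
\[
(u',c')=\bigl(2+\kappa u,\ 1+\kappa c-a(1-\kappa)\bigr)
\]
is permissible.
\end{lemma}

\begin{proof}
The inequalities $0\le c'\le\min\{k,u'/2\}$ are readily checked. Let $f\in\mathcal F_j$. Write $f_d$ for the part of $f$ with $d\mid x$, and $f^{(m)}$ for the part with $(x,m)=1$. Let $\mathfrak B$ be the set of $\alpha\in[0,1)$ for which $|f_d(\alpha)|>2^{-j-1}|f(\alpha)|$ for some $d>1$. There are $O(R^\nu)$ relevant $d$ with $\nu$ prime factors, and for each of them $f_d(\alpha)=g(\alpha d^k)$ with $g\in\mathcal F_{j-\nu}$. Hence
\begin{equation}\label{4.2}
\int_{\mathfrak B}|f(\alpha)|^{u'}\d\alpha\ll\sum_{\nu=1}^jR^\nu U_{u'}(j-\nu).
\end{equation}

For $P^{1/2}\le V\le P$, let $\mathcal E$ be the set of $\alpha\in[0,1)\setminus\mathfrak B$ with $|f(\alpha)|>V$, and put $\Theta=V^{-u}P^{u-c}$. We shall show that
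\begin{equation}\label{4.3}
\mes\mathcal E\lesssim PV^{-2}\Theta^\kappa P^{a(1-\kappa)}=V^{-u'}P^{u'-c'}.
\end{equation}
If $\Theta\ge P^a$, this follows from Parseval's identity. Otherwise, define $M_0$ by $M_0^{b+c}=P^a/\Theta$. Since $\Theta\ge P^{-c}$, we have $1<M_0\le P$. Choose $M=R^i$ with $M\le M_0<RM$, and let $g$ be as in \eqref{2.1}. Put $w(\beta)=|g(\beta)|$ when $|g(\beta)|>V/(2M)$, and $w(\beta)=0$ otherwise. For $1\le v\le2$, the permissibility of $(u,c)$ gives
\begin{equation}\label{4.4}
\int_0^1w(\beta)^v\d\beta\ll(V/M)^{v-u}U_u(j-i)\lesssim(V/M)^v\Theta M^c.
\end{equation}

When $\alpha\in\mathcal E$, one has $\sum_mw(\alpha m^k)\ge V/2$. Moreover, the identity $f^{(m)}=\sum_{d\mid m}\mu(d)f_d$ shows that $|f^{(m)}(\alpha)|\ge V/2$ for every $m\in\mathcal D_i$. By Lemma \ref{l2.1}, therefore,
\[
V^3\mes\mathcal E\ll\sum_{m\in\mathcal D_i}\int_0^1|f^{(m)}(\alpha)|^2w(\alpha m^k)\d\alpha
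\ll\int_0^1\bigl(MP+|G(\beta)|\bigr)w(\beta)\d\beta.
\]
H\"older's inequality, Lemma \ref{l4.1} and \eqref{4.4} now yield
\[
\mes\mathcal E\lesssim PV^{-2}\Theta M^c
\Bigl(1+\bigl(P^a\Theta^{-1}M^{-b-c}\bigr)^{1/t}\Bigr)
\lesssim PV^{-2}\Theta M_0^c,
\]
which is \eqref{4.3}.

The set on which $|f|\le P^{1/2}$ contributes at most $P^{u'/2}\le P^{u'-c'}$ to the $u'$-th moment. On summing \eqref{4.3} dyadically and recalling \eqref{4.2}, we obtain
\[
U_{u'}(j)\ll R^CP^{u'-c'}+\sum_{\nu=1}^jR^\nu U_{u'}(j-\nu),
\]
with $C$ independent of $j$. Since $u'-c'\ge1$, induction on $j$ gives $U_{u'}(j)\ll R^CP^{u'-c'}$ with the same $C$.
\end{proof}

\begin{corollary}\label{c4.3}
The pair $(5.12,2.56)$ is permissible for $k=3$, the pair $(6.595,3.120)$ for $k=4$, and the pair $(8.386,3.760)$ for $k=5$.
\end{corollary}

\begin{proof}
Iterate the case $t=2$ of Lemma \ref{l4.2}, starting from $(2,1)$. We obtain permissible pairs $(2c,c)$, with $c$ increasing to the positive root of $c^2-c=k+1$. By H\"older's inequality, the pair $(2c,c)$ is therefore permissible whenever $c\ge1$ and $c^2-c<k+1$. We take $c=2.56$ for $k=3$, and $c=2.79$ for $k=4$.

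When $k=4$, one application of the case $t=4$ then gives the pair $(6.5940\ldots,3.1203\ldots)$. When $k=5$, we start from the pair $(6,3)$ supplied by Theorem \ref{t1.4}. Three applications of the case $t=4$ give in turn
\[
\bigl(\tfrac{134}{19},\tfrac{64}{19}\bigr),\quad
\bigl(\tfrac{180}{23},\tfrac{83}{23}\bigr),\quad
\bigl(\tfrac{3782}{451},\tfrac{1696}{451}\bigr)=(8.3858\ldots,3.7605\ldots).\qedhere
\]
\end{proof}

\section{Higher moments}
For larger $k$ we feed Theorem \ref{t1.4} into Wooley's iteration \cite{Woo92,Woo93}. We need it for real moments and for the classes $\mathcal F_j$, so we supply a proof. The formulation follows that of Davidson \cite[\S3]{Dav}.

\begin{lemma}\label{l5.1}
Let $(u,c)$ be permissible, and define
\[
A_0=1\quad\text{and}\quad A_l=\frac12+\frac{c}{2k}A_{l-1}\quad(l\ge1).
\]
Let $\Psi\in\mathbb Z[z]$ have degree $l\le k$ and leading coefficient of modulus at most $R^K$. Let $\mathcal Z$ be a set of integers in an interval of length $T$, where $1\le T\le R^K$, and put $F(\alpha)=\sum_{z\in\mathcal Z}e(\alpha\Psi(z))$. Then, uniformly for $f\in\mathcal F_j$ and $D\in\mathbb N$, one has
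\[
\int_0^1|F(\alpha)|^2|f(D\alpha)|^u\d\alpha\ll_{j,K}R^{C_l}T^{2A_l}P^{u-c},
\]
where $C_l$ is independent of $j$ and $K$.
\end{lemma}

\begin{proof}
Observe that $\frac12\le A_l\le1$, and that the case $l=0$ is trivial. We use induction on $l$ and, for each $l\ge1$, on $\lfloor\log T/\log R\rfloor$, treating all $j$ and $K$ together.

Only $O(1)$ primes in $(R,2R]$ divide the leading coefficient of $\Psi$. Sort the terms of $f$ according to which of these primes divide $x$. This splits $f(D\alpha)$ into $O(1)$ sums of the same shape, with $j$ no larger and $D$ altered. We may therefore suppose that no such prime lies in any $\mathcal P_i$.

Let $M=R^i$, where $i$ is the largest integer with $R^{ik}\le T^{A_{l-1}}$. Then $TM^c\le T^{2A_l}$. If $i>j$, the trivial bound for $f$ shows that the integral is $O(TP^u)=O(TM^cP^{u-c})$, which suffices. Suppose then that $i\le j$.

Let $F_d$ be the part of $F$ with $d\mid\Psi'(z)$, and let $F^{(m)}$ be the part with $(\Psi'(z),m)=1$. Here $m\in\mathcal D_i$, and $d$ runs over the divisors of elements of $\mathcal D_i$. For each $\alpha$, either $|F|\le2^{i+1}|F_d|$ for some $d>1$, or else $|F|\le2|F^{(m)}|$ for all $m$. By \eqref{2.1} and H\"older's inequality, the integrand is therefore
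\begin{equation}\label{5.1}
\ll\sum_{d>1}|F_d(\alpha)|^2|f(D\alpha)|^u
+M^{u-1}\sum_m|F^{(m)}(\alpha)|^2|g(Dm^k\alpha)|^u.
\end{equation}

The sum $F_d$ is supported on $O(1)$ classes modulo $d$. On each of them, substitute $z=z_0+dy$ and apply the inner inductive hypothesis, with $T/d\ge1$ in place of $T$. There are $O(R^\nu)$ choices of $d$ with $\nu$ prime factors, and $2A_l\ge1$. The first sum in \eqref{5.1} thus contributes
\[
\ll R^{C_l}P^{u-c}\sum_{\nu=1}^iR^\nu(TR^{-\nu})^{2A_l}\ll R^{C_l}T^{2A_l}P^{u-c}.
\]

To the second sum we apply Lemma \ref{l2.1}. There are $O(T)$ diagonal terms. The others form $O(TM^{-k})$ exponential sums, with the integral polynomials $(\Psi(z+hm^k)-\Psi(z))/m^k$ of degree $l-1$. Each of these is estimated by Schwarz's inequality and the outer inductive hypothesis. The second sum thus contributes
\[
\ll R^CM^u\bigl(T+T^{1+A_{l-1}}M^{-k}\bigr)(P/M)^{u-c}\ll R^{C+k}TM^cP^{u-c},
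\]
where $C$ depends only on $C_{l-1}$ and on the pair $(u,c)$. We may take $C_l=C+k$.
\end{proof}

On taking $F=f$, $T=2^jP$ and $D=1$, and solving the recurrence for $A_k$, we obtain the following conclusion.

\begin{corollary}\label{c5.2}
If $(u,c)$ is permissible, then so is $(u+2,c')$, where
\[
c'=c+\frac{2(k-c)}{2k-c}\Bigl(1-\Bigl(\frac c{2k}\Bigr)^k\Bigr).
\]
\end{corollary}

We can now deduce our main results from Theorem \ref{t2.2}.

\begin{proof}[Proof of Theorems \ref{t1.1} and \ref{t1.2}]
The pairs $(u,c)$ in the following table are permissible. The first three come from Corollary \ref{c4.3}. The others result from $\nu$ applications of Corollary \ref{c5.2} to the pair $(k+1,(k+1)/2)$, with the final value of $c$ rounded down.
\[
\setlength{\arraycolsep}{3pt}
\begin{array}{c|cccccccccc}
k&3&4&5&6&7&8&9&10&11&12\\ \hline
\nu&&&&1&2&2&3&3&3&4\\
u&5.12&6.595&8.386&9&12&13&16&17&18&21\\
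c&2.56&3.120&3.760&4.087&5.110&5.639&6.641&7.178&7.708&8.710
\end{array}
\]
Summing over these ten exponents, we find that
\[
\sum\frac1u<0.9621\quad\text{and}\quad\sum\frac c{ku}>0.7271.
\]

For the last exponent $l$, start from $(l+1,(l+1)/2)$ and apply Corollary \ref{c5.2} until $u$ is $27$ or $28$. This takes at least five steps. So long as $c\le2l/3$, each step increases $c$ by more than $0.49$. Since $(l+1)/2+2.45>2l/3$ for $l\le17$, the final pair has $c\ge2l/3$. Its contributions to the two sums in \eqref{2.2} are thus at most $1/27$ and at least $1/42$, respectively. But
\[
0.9621+\tfrac1{27}<1\quad\text{and}\quad0.7271+\tfrac1{42}>\tfrac34,
\]
and so Theorem \ref{t2.2} applies with $r=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.3}]
Put $\Sigma=\max\{1,\sum_{i\ge3}1/(k_i+1)\}$, so that $\sum_{i\ge3}1/k_i>\Sigma$. By Theorem \ref{t1.4}, the pairs $((k_i+1)\Sigma,(k_i+1)/2)$ are permissible, and they satisfy \eqref{2.2} with $r=2$.
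\end{proof}

\section{The minor arc contribution}
It remains to prove Theorem \ref{t2.2}, whose hypotheses we now assume. Since $c_i\le u_i/2$, it follows from \eqref{2.2} that $\theta>2$. Fix $\eta$ with $0<\eta<1/k_s$, so small that
\[
\delta:=2\Lambda+r/2-2-s\eta>0.
\]
Next fix an integer $J$, large in terms of $\eta$, $\delta$ and the permissible pairs. Put $R=n^{1/J}$, $L=\log n$ and $P_i=n^{1/k_i}$. Implicit constants may depend on $J$, but the powers of $R$ concealed by $\lesssim$ do not.

Divide the primes in $(R,2R]$ as evenly as possible into sets $\mathcal P_1,\ldots,\mathcal P_J$. Put $j_i=0$ for $i\le r$. For $i>r$, let $j_i$ be the largest integer with $R^{j_i}\le P_in^{-\eta}$. Write $Z_i=P_iR^{-j_i}$, and define
\[
f_i(\alpha)=\sum_{m\in\mathcal D_{j_i}}\ \sum_{1\le z\le Z_i}e\bigl(\alpha(mz)^{k_i}\bigr)
\quad\text{and}\quad
\mathscr F(\alpha)=f_1(\alpha)\cdots f_s(\alpha).
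\]
Then $\mathscr F(0)\gg n^\theta L^{-sJ}$. An integer occurs $O(1)$ times as a product $mz$, so it suffices to prove that
\begin{equation}\label{6.1}
\int_0^1\mathscr F(\alpha)e(-n\alpha)\d\alpha\gg\mathscr F(0)n^{-1}.
\end{equation}

We work modulo $1$. For $Q\le n^{1/2}$, let $\grM(Q)$ be the union of the arcs $|q\alpha-a|\le Q/n$ with $1\le a\le q\le Q$ and $(a,q)=1$, and put $\grN(Q)=\grM(Q)\setminus\grM(Q/2)$. Let $\grK$ be the union of the arcs $|\alpha-a/q|\le L/n$ with $1\le a\le q\le L$ and $(a,q)=1$, and let $\grk$ be its complement. The next lemma is an analogue of \cite[Theorem 4.2]{BWL}.

\begin{lemma}\label{l6.1}
When $i>r$ and $1\le Q\le n^{1/2}$, one has
\[
\int_{\grM(Q)}|f_i(\alpha)|^{u_i}\d\alpha\lesssim P_i^{u_i}n^{-1}Q^{2-2c_i/k_i+2c_i\eta}.
\]
\end{lemma}

\begin{proof}
We drop the index $i$. Let $\nu$ be the largest integer with $\nu\le j$ and $R^{\nu k}\le Q^2$, and put $X=R^\nu$ and $V=2^jP/X$. Then $X\ge R^{-1}Q^{2/k-2\eta}$. By \eqref{2.1}, there is $g\in\mathcal F_\nu$ with $|f(\alpha)|\ll\sum_{v\le V}|g(\alpha v^k)|$. For $q\le Q$ one has $\sum_{v\le V}(v,q)/v\ll n^\eps$, and so H\"older's inequality gives
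\begin{equation}\label{6.2}
|f(\alpha)|^u\lesssim\sum_{v\le V}\Bigl(\frac v{(v,q)}\Bigr)^{u-1}|g(\alpha v^k)|^u.
\end{equation}

Fix $v$ and a divisor $d$ of $v$, and consider the arcs of $\grM(Q)$ with $(v,q)=d$. The map $\alpha\mapsto\beta=\alpha v^k$ sends the arc about $a/q$ into the interval $|q'\beta-a'|\le QV^k/n$, where $a'/q'$ is $av^k/q$ in lowest terms. Here $q/q'$ divides $d^k$, and $a$ is determined modulo $q'$ by $a'$ and $q$. Each fraction $a'/q'$ modulo $1$ therefore arises from $O(n^\eps d^k)$ arcs.

A symmetric convex region in the plane of area $S$ contains $O(1+S)$ primitive lattice points. Hence a given $\beta$ lies in
\[
O(1+Q^2V^k/n)=O(Q^2X^{-k})
\]
of these intervals. On integrating \eqref{6.2} and recalling that $u\ge k+1$, we infer that
\[
\int_{\grM(Q)}|f(\alpha)|^u\d\alpha
\lesssim Q^2X^{-k}U_u(\nu)\sum_{v\le V}v^{u-1-k}\sum_{d\mid v}d^{k+1-u}
\lesssim P^{u-k}Q^2X^{-c}.
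\]
The lower bound for $X$ completes the proof.
\end{proof}

On arcs of small height we use the sum over $z$. Write
\[
S_i(q,a)=\sum_{x=1}^qe(ax^{k_i}/q)
\quad\text{and}\quad
v_i(\beta;m)=\int_0^{Z_i}e\bigl(\beta(mz)^{k_i}\bigr)\d z.
\]
For $m\in\mathcal D_{j_i}$ one has $P_i\le mZ_i\ll P_i$. Splitting into residue classes and summing by parts therefore gives
\begin{equation}\label{6.3}
\sum_{1\le z\le Z_i}e\Bigl(\Bigl(\frac aq+\beta\Bigr)(mz)^{k_i}\Bigr)
=\frac{S_i(q,am^{k_i})}q\,v_i(\beta;m)+O\bigl(q(1+n|\beta|)\bigr).
\end{equation}
When $(a,q)=1$, we have $S_i(q,a)\ll q^{1-1/k_i}$ by \cite[Theorem 4.2]{Vau97}. This bound and an integration by parts show that
\begin{equation}\label{6.4}
S_i(q,am^{k_i})\ll(q,m)q^{1-1/k_i}
\quad\text{and}\quad
v_i(\beta;m)\ll Z_i(1+n|\beta|)^{-1/k_i}.
\end{equation}

\begin{lemma}\label{l6.2}
One has $\int_\grk|\mathscr F(\alpha)|\d\alpha=o(\mathscr F(0)n^{-1})$.
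\end{lemma}

\begin{proof}
By Dirichlet's theorem, $\grk$ is covered by the sets $\grN(Q)$ with $Q=2^{-h}n^{1/2}>L$ and $h\ge0$.

Suppose first that $Q>n^{\eta/2}$. For $i\le r$, the classical estimate for quadratic Weyl sums gives $f_i(\alpha)\ll n^{1/2+\eps}Q^{-1/2}$ on $\grN(Q)$ (see \cite[Theorems 4.1 and 4.2]{Vau97}). Also $\mes\grM(Q)\ll Q^2/n$. H\"older's inequality, \eqref{2.2} and Lemma \ref{l6.1} thus show that
\[
\int_{\grN(Q)}|\mathscr F(\alpha)|\d\alpha
\lesssim n^{\theta-1}Q^{2-2\Lambda+s\eta-r/2}=n^{\theta-1}Q^{-\delta}.
\]
Since $J$ is large, these $Q$ contribute $O(n^{\theta-1-\delta\eta/4})$ in total, which is acceptable.

Suppose next that $Q\le n^{\eta/2}$. For $q\le Q$, the mean of $(q,m)$ over $m\in\mathcal D_{j_i}$ is $1$ if $q\le R$, and is $O(L^J)$ otherwise. In either case it is $O(q^\eps)$. As $Z_i\ge n^\eta\ge Q^2$, it follows from \eqref{6.3} and \eqref{6.4} that $f_i(\alpha)\ll f_i(0)Q^{\eps-1/k_i}$ on $\grN(Q)$. Hence
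\[
\int_{\grN(Q)}|\mathscr F(\alpha)|\d\alpha\ll\mathscr F(0)n^{-1}Q^{2-\theta+\eps}.
\]
Since $\theta>2$, summation over $Q>L$ completes the proof.
\end{proof}

\section{The major arc contribution}
On $\grK$ we have $q\le L<R$. Thus $(q,m)=1$ and $S_i(q,am^{k_i})=S_i(q,a)$ for all $m\in\mathcal D_{j_i}$. It follows from \eqref{6.3} that
\begin{equation}\label{7.1}
\int_\grK\mathscr F(\alpha)e(-n\alpha)\d\alpha
=\mathfrak S(n;L)\sum_{\mathbf m}\mathfrak J(\mathbf m)+o(\mathscr F(0)n^{-1}),
\end{equation}
where $\mathbf m$ runs over $\mathcal D_{j_1}\times\cdots\times\mathcal D_{j_s}$, and
\begin{align*}
\mathfrak S(n;L)&=\sum_{q\le L}\sum_{\substack{a=1\\(a,q)=1}}^q
q^{-s}S_1(q,a)\cdots S_s(q,a)e(-an/q),\\
\mathfrak J(\mathbf m)&=\int_{-L/n}^{L/n}v_1(\beta;m_1)\cdots v_s(\beta;m_s)e(-\beta n)\d\beta.
\end{align*}

The first of these is a partial sum of the usual singular series for \eqref{1.1}. It is proved in \cite[\S7, especially Lemma 7.2]{BWF} that when $\theta>2$ and $s\ge4k_1$, this series converges absolutely and uniformly in $n$, and is bounded below by a positive constant. Both conditions hold here, so $\mathfrak S(n;L)\gg1$ for large $n$.

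By \eqref{6.4}, extending the integral $\mathfrak J(\mathbf m)$ to the real line changes it by $O(Z_1\cdots Z_sn^{-1}L^{1-\theta})$. By Fourier inversion, the completed integral is the value at $n$ of the continuous density of $\sum_i(m_iz_i)^{k_i}$ with respect to Lebesgue measure on the box $0\le z_i\le Z_i$. Since $(m_iZ_i)^{k_i}\ge n$, the upper limits do not affect this density on $(0,n]$. Dirichlet's integral formula therefore gives the value
\[
\frac{\Gamma(1+1/k_1)\cdots\Gamma(1+1/k_s)}{\Gamma(\theta)}\,
\frac{n^{\theta-1}}{m_1\cdots m_s}\gg\frac{Z_1\cdots Z_s}n.
\]
Summing over $\mathbf m$, we see that the right hand side of \eqref{7.1} is $\gg\mathscr F(0)n^{-1}$. Together with Lemma \ref{l6.2}, this confirms \eqref{6.1}. Theorem \ref{t2.2} is thereby proved, and with it Theorems \ref{t1.1}, \ref{t1.2} and \ref{t1.3}.

\end{document}
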